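\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\jet}{\mathrm j}

\title{\bf Logarithmic Estimates on Circular Kakeya Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a planar set contains a circle of every radius in $[1,2]$, then its $\delta$-neighbourhood has area at least
$$c\,(\log\tfrac1\delta)^{-2}(\log\log\tfrac1\delta)^{-C}.$$
The exponent $2$ is optimal. We also replace the loss $\delta^{-\epsilon}$ in Wolff's $L^3$ circular maximal inequality by a power of $\log\frac1\delta$, and we find the optimal power on $L^p$ for $p>3$. The same results hold for graphs of polynomials of degree $k$, with exponent $k$.
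\end{abstract}

\section{Introduction}

Call $F\subset\R^2$ a \emph{circular Kakeya set} if it contains a circle of every radius in $[1,2]$. Write $F_\delta$ for its $\delta$-neighbourhood, and $S^\delta(z,r)$ for the $\delta$-neighbourhood of the circle with centre $z$ and radius $r$. The associated maximal operator is
$$W_\delta f(r)=\sup_{z\in\R^2}\frac1{|S^\delta(z,r)|}\int_{S^\delta(z,r)}|f|,\qquad r\in[1,2].$$
For $0<\delta<\frac1{100}$ we put $L=\log\frac1\delta$.

For ordinary Kakeya sets in the plane, the least possible order of $|F_\delta|$ is $L^{-1}$, by C\'ordoba \cite{Co} and Keich \cite{Ke}. The corresponding problem for circles has remained open. Besicovitch--Rado \cite{BR} and Kinney \cite{Ki} found circular Kakeya sets of measure zero. Kolasa--Wolff \cite{KW} gave examples with $|F_\delta|\lesssim L^{-2}(\log L)^2$, and Yang--Zhong \cite{YZ} removed the last factor for parabolas and related families.

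In the other direction, Wolff \cite{W97} proved $\|W_\delta\|_{3\to3}\lesssim_\epsilon\delta^{-\epsilon}$, and hence $|F_\delta|\gtrsim_\epsilon\delta^\epsilon$. There are several later proofs and extensions \cite{W00,Sc,KOV,PYZ}, including Zahl's theorem \cite{Za} for families with any number of parameters. All of them carry a loss $\delta^{-\epsilon}$. Such a loss is harmless in dimension estimates such as \cite{Liu,Xie}, but it hides the logarithms. To our knowledge, no bound $|F_\delta|\gtrsim L^{-C}$ was known for any $C$.

We prove such a bound and determine the exponent.

\begin{thm}\label{circ}
There is an absolute constant $C$ for which the following hold.
\begin{enumerate}
\item[(i)] $\|W_\delta\|_{L^3(\R^2)\to L^3[1,2]}\lesssim L^C$.
\item[(ii)] For $3<p<\infty$, we have $L^{2/p}\lesssim\|W_\delta\|_{L^p(\R^2)\to L^p[1,2]}\lesssim_p L^{2/p}(\log L)^{C/p}$.
\item[(iii)] Every circular Kakeya set satisfies $|F_\delta|\gtrsim L^{-2}(\log L)^{-C}$. For each $\delta$ there is one with $|F_\delta|\lesssim L^{-2}$.
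\end{enumerate}
\end{thm}

Next fix $k\ge2$, and let $\mathcal P_k$ be the set of polynomials of degree at most $k$ with coefficients in $[-2^k,2^k]$. For $a\in[0,1]$, let $W^k_\delta f(a)$ be the supremum of the averages of $|f|$ over the sets $\{|x|\le1,\ |y-P(x)|\le\delta\}$, where $P\in\mathcal P_k$ has $x^k$-coefficient $a$.

\begin{thm}\label{poly}
There is $C=C(k)$ such that $\|W^k_\delta\|_{k+1\to k+1}\lesssim L^C$ and
$$L^{k/p}\lesssim\|W^k_\delta\|_{p\to p}\lesssim_p L^{k/p}(\log L)^{C/p}\qquad\text{for }k+1<p<\infty.$$
\end{thm}

Both theorems come from two multiplicity estimates. A \emph{$k$-family} with constant $A\ge1$ is a collection $\{f_w\}_{w\in\Omega}$ of real analytic functions on $[-2,2]$ with the following properties. The set $\Omega\subset\R^{k+1}$ has diameter at most $A$, each graph lies in an algebraic curve of degree at most $A$, and
\begin{equation}\label{cin}
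A^{-1}\|f_w-f_{w'}\|_{C^{k+1}}\le|w-w'|\le A\max_{0\le j\le k}|(f_w-f_{w'})^{(j)}(x)|
\end{equation}
for all $w,w',x$. All measures on parameters or functions will be finitely supported, and $\|\omega\|$ denotes total mass. We call $\omega$ \emph{$\delta$-Frostman} if $\omega(B(w,r))\le r$ for all $w$ and all $r\ge\delta$. Its multiplicity function is
$$u_\delta[\omega](x,y)=\delta^{-1}\omega\{w:|y-f_w(x)|\le\delta\}\,\mathbf 1_{|x|\le1}.$$
In the next two theorems $k\ge2$, $q=1+\frac1k$, $0<\delta\le1$, and $\omega$ is a $\delta$-Frostman measure on the parameter set of a $k$-family.

\begin{thm}\label{A}
We have $\int u_\delta[\omega]^q\lesssim(\log\frac2\delta)^C\|\omega\|$.
\end{thm}

\begin{thm}\label{B}
For $\lambda\ge2$, we have $|\{u_\delta[\omega]\ge\lambda\}|\lesssim(\log\frac2\delta)\,\lambda^{-q}(\log\lambda)^C\|\omega\|$.
\end{thm}

For circles, Theorem \ref{B} is a logarithmic counterpart of the multiplicity bound \cite[Lemma 5.1]{KOV} used by Liu in \cite{Liu}.

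We describe the proofs for $k=2$. One step is patterned on the count behind Liu's bound $s+t/3$ for circular Furstenberg sets \cite{Liu}. One chooses a point from each of three separated arcs. Separation makes the resulting triple rigid, so one can count triples in two ways.

We apply a similar count to two tangent curves $f$ and $g$, lifted to the three-dimensional space of points and slopes. Move along a translate of the lift of $f$, switch to a translate of the lift of $g$ at time $t_1$, switch back at time $t_2$, and stop at time $t_3$. When the times come from separated intervals, the endpoint determines the triple. Hence the endpoints fill a definite volume, and the paths cannot all stay in one cell of a polynomial partition. Each tangency therefore forces a crossing of the zero set, and B\'ezout's theorem bounds the number of crossings. The result is Lemma \ref{tang}, a tangency estimate of the type in \cite{W00,Za} with no $\epsilon$-loss. It leads to Theorem \ref{A}.

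For Theorem \ref{B}, we show that relative angles smaller than $\lambda^{-C}$ contribute a negligible amount. At each of the $\log\frac2\delta$ possible distances between two curves, only $O(\log\lambda)$ scales then remain, and Theorem \ref{A} applies to those.

Several other ideas are borrowed. Bisecting many boxes at once and counting crossings along translates is from Guth \cite{G10}. Lifting was combined with the polynomial method, for exact tangencies, by Ellenberg--Solymosi--Zahl \cite{ESZ}. Alternating between two families of curves goes back to Christ \cite{Ch}. In Section 4 we use the iteration scheme of \cite{G15}, and we read a convolution estimate as a Loomis--Whitney inequality, as F\"assler--Pinamonti \cite{FP} do.

We do not remove the factors $\log L$, and we do not find the optimal power of $L$ at $p=k+1$. The following variant of the constructions in \cite{KW,Ke,YZ} proves the second assertion of Theorem \ref{circ}(iii). Testing on the indicator of the neighbourhood gives the lower bounds for the operator norms.

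\begin{example}
Let $M=\lfloor\frac14\log_2\frac1\delta\rfloor$, $\sigma=4^{-M}$, $\alpha_j=2\pi j/M$ and $e(\alpha)=(\cos\alpha,\sin\alpha)$. For $r_0\in\sigma\Z\cap[1,2)$ and $\epsilon_1,\epsilon_2,\ldots\in\{0,1\}$, take the circle with radius $r_0+\sigma\sum_j\epsilon_j2^{-j}$ and centre $-\sigma\sum_j\epsilon_j2^{-j}e(\alpha_j)$. Their union $F$ is a circular Kakeya set. Since $\delta\le\sigma^2$, a point $te(\alpha)$, $t>0$, within $\delta$ of this circle satisfies
$$t=r_0+\sigma\sum_j\epsilon_j2^{-j}\bigl(1-\cos(\alpha-\alpha_j)\bigr)+O(\sigma^2).$$
If $\alpha\in[\alpha_{i-1},\alpha_i]$ with $1\le i\le M$, the terms with $j\ge i$ contribute $O(\sigma2^{-i}M^{-2})$. So $t$ lies in one of $2^{i-1}/\sigma$ intervals of length $O(\sigma2^{-i}M^{-2}+\sigma^2)$. Hence $|F_\delta|\lesssim M^{-2}$.

For polynomials use $\sum_j\epsilon_j2^{-j}(x-x_j)^k$ with $x_j=\min\{1,-1+2j/M\}$. Over $x\in[x_{i-1},x_i]$ the terms with $j\ge i$ contribute $O(2^{-i}M^{-k})$. The union of the vertical $\delta$-neighbourhoods therefore has area $O(M^{-k})$.
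\end{example}

Section 2 contains the reductions and states the tangency lemma. Theorems \ref{A} and \ref{B} are proved in Sections 3 and 4. The tangency lemma is proved in Section 5.

\section{Preliminaries}

Implicit constants may depend on $k$, $A$ and the exponents. We write $A'\ge A$ for a sufficiently large constant depending on $k$ and $A$. The scales $\delta,\eta,\theta,\rho$ are dyadic, which costs only constants, and $N=\log_2\frac2\delta$.

\begin{rem}
We deduce Theorems \ref{circ} and \ref{poly} from Theorems \ref{A} and \ref{B}.

(i) The set $\mathcal P_k$ is a $k$-family. For circles, divide $\R^2\times[1,2]$ into cubes of side $\frac1{100}$. Each point of the plane meets annuli from $O(1)$ cubes. For one cube, divide the annuli into $O(1)$ sectors. After a rigid motion and a horizontal stretch, the pieces in one sector lie in vertical $O(\delta)$-neighbourhoods of the graphs over $[-1,1]$ of
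$$f_w(x)=w_2+\sqrt{w_3^2-(x/8-w_1)^2},\qquad|w_1|\le\tfrac18.$$
These form a $2$-family, because the centre and radius are smooth functions of $(x,f_w,f_w',f_w'')$. So Theorems \ref{A} and \ref{B} hold, with $k=2$, for full annuli with arbitrary centres.

(ii) Take $\delta$-spaced radii, or leading coefficients, and choose one $2\delta$-neighbourhood $S_i$ for each. By duality, the norm of the maximal operator on $L^p$ is controlled by the best constant, over all choices, in
$$\Bigl\|\sum_ig_i\mathbf 1_{S_i}\Bigr\|_{p'}\le\mathrm{const}\cdot\Bigl(\delta\sum_i|g_i|^{p'}\Bigr)^{1/p'}.$$
If $g=\mathbf 1_G$, then $u=\sum g_i\mathbf 1_{S_i}$ is, up to constants, the multiplicity function of a Frostman measure of mass $\delta\#G$. Theorem \ref{A} settles this case for $p'=q$. A general normalised $g$ satisfies $|g_i|\le1/\delta$, and splitting it dyadically costs one more factor $N$.

For $1<p'<q$, put $\Lambda=L^k(\log L)^{C_1}$ with $C_1$ large. Since $\int u\lesssim\delta\#G$, Theorem \ref{B} gives
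$$\int u^{p'}\lesssim\bigl(\Lambda^{p'-1}+L\Lambda^{p'-q}(\log\Lambda)^C\bigr)\delta\#G\lesssim\Lambda^{p'-1}\delta\#G.$$
Real interpolation between two such restricted estimates gives the strong bound with norm $O(\Lambda^{1/p})$. Finally, $W_\delta\mathbf 1_{F_\delta}=1$ for a circular Kakeya set, so $|F_\delta|\gtrsim\Lambda^{-1}$.
\end{rem}

Let $\cN_k(A)$ be the class of analytic functions on $[-2,2]$ with $\max_{j\le k+1}\|f^{(j)}\|_\infty\le A$ whose graphs lie in algebraic curves of degree at most $A$. We define $u_\delta[\omega]$ for measures on this class as before. Write $\jet f=(f,f',\dots,f^{(k-1)})$.

\begin{defn}
Let $\theta\le\frac12$. A \emph{$\theta$-grid of order $k$} consists of the points $R=(x_R,y_R)$, called \emph{cells}, where $x_R\in\theta\Z\cap[-1,1]$ and $y_R$ runs through a translate of $\prod_{j=0}^{k-1}\theta^{k-j}\Z$. The translate may depend on $x_R$. Let $P_R$ be the polynomial of degree less than $k$ with $\jet P_R(x_R)=y_R$. For $f\in\cN_k(A)$ we write $f\sim R$ if
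$$|(f-P_R)^{(j)}(x_R)|\le20A\theta^{k-j}\qquad(0\le j<k).$$
\end{defn}

Unless a grid is given, we use the untranslated one. Each $f$ satisfies $f\sim R$ for $O(1)$ cells with a given $x_R$. If $f\sim R$, then Taylor's formula shows that
$$f_R(t)=\theta^{-k}(f-P_R)(x_R+\theta t)$$
belongs to $\cN_k(A')$. The corresponding map of the plane,
$$\Phi_R(x,y)=\bigl(\theta^{-1}(x-x_R),\ \theta^{-k}(y-P_R(x))\bigr),$$
has Jacobian $\theta^{-k-1}$. Let $\omega_R$ be $\theta^{-k}$ times the image of $\omega|_{\{f\sim R\}}$ under $f\mapsto f_R$. Then $\sum_Ru_\eta[\omega_R]\circ\Phi_R\lesssim u_{\eta\theta^k}[\omega]$ pointwise. For $q\ge1$ this gives the first inequality below, and the second is H\"older's:
\begin{equation}\label{sumu}
\sum_R\theta^{k+1}\int u_\eta[\omega_R]^q\lesssim\int u_{\eta\theta^k}[\omega]^q,\qquad\|\omega\|^q\lesssim\int u_1[\omega]^q.
\end{equation}

If $R$ is a cell at scale $\theta'\le\theta/16$, we choose a \emph{parent} $T$ at scale $\theta$ with
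$$|x_T-x_R|\le\theta,\qquad|(P_R-P_T)^{(j)}(x_T)|\le\theta^{k-j}\quad(0\le j<k).$$
By Taylor's formula, $f\sim R$ implies $f\sim T$. Rescaling by $T$ sends the children of $T$ into a $(\theta'/\theta)$-grid, and $f\sim R$ implies the same relation between $f_T$ and the image of $R$.

Call a pair of intervals $J_1,J_2$ \emph{separated} if their distance is at least $\frac1{2A}$. Given such a pair and measures $\omega_1,\omega_2$ on $\cN_k(A)$, put
$$\mu_i(R)=\omega_i\{f:f\sim R,\ f^{(k)}(x_R)\in J_i\}.$$
Define $\omega_{i,R}$ like $(\omega_i)_R$, keeping only the functions counted here. Thus $\|\omega_{i,R}\|=\theta^{-k}\mu_i(R)$. The following tangency lemma is proved in Section 5.

\begin{lem}\label{tang}
Let $k\ge2$ and let $J_1,J_2$ be separated. For every finite subset $\cR$ of a $\theta$-grid,
$$\sum_{R\in\cR}\min\{\mu_1(R),\mu_2(R)\}\lesssim(\#\cR)^{\frac1{k+1}}(\|\omega_1\|+\|\omega_2\|).$$
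\end{lem}

For transversal intersections we use an elementary fact. If $|h''|\le2A$ and $I$ is an interval of length $O(\theta)$, then
\begin{equation}\label{trans}
|\{x\in I:|h(x)|\le2\delta,\ |h'(x)|\ge\theta\}|\lesssim\delta/\theta.
\end{equation}
Indeed, cut $I$ into $O(1)$ pieces of length at most $\theta/(4A)$. On each piece meeting the set, $|h'|\ge\theta/2$.

\begin{defn}
Let $\omega_1,\omega_2$ be measures on $\cN_k(A)$, with $k\ge1$, and let $0\le\beta\le1$. Define
$$v_k^\beta[\omega_1,\omega_2;\delta](x,y)=\delta^{-2}\mathbf 1_{|x|\le1}\iint(\delta+|h'(x)|)^{-\beta}\,d\omega_1(f)\,d\omega_2(g),\qquad h=f-g,$$
where the integral is over the pairs satisfying
$$|y-f(x)|\le\delta,\qquad|y-g(x)|\le\delta,\qquad\max\{\delta,|h'(x)|,\dots,|h^{(k)}(x)|\}\ge1/A.$$
\end{defn}

This function is supported in a set of area $O(1)$. By \eqref{trans},
\begin{equation}\label{base}
\int v_k^\beta\lesssim\|\omega_1\|\|\omega_2\|\qquad\text{if }k=1\text{ or }\delta\gtrsim1.
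\end{equation}

\begin{lem}\label{dec}
Let $k\ge2$, fix a dyadic $\theta_0\le1/(8A^2)$, and let $\delta\le\theta_0^k$. Then
$$v_k^\beta[\omega_1,\omega_2;\delta]\le v_{k-1}^\beta[\omega_1,\omega_2;\delta]+\sum_{J_1,J_2}\ \sum_{\delta^{1/k}\le\theta\le\theta_0}\theta^{-k\beta}\sum_Rv_{k-1}^\beta[\omega_{1,R},\omega_{2,R};\delta\theta^{-k}]\circ\Phi_R.$$
Here $(J_1,J_2)$ runs through $O(1)$ separated pairs, $R$ runs through the $\theta$-grid of order $k$, and the functions on the right are defined with the constant $A'$.
\end{lem}

\begin{proof}
Consider a pair $f,g$ counted at $(x,y)$. If $|h^{(j)}(x)|>\theta_0^{k-j}$ for some $1\le j<k$, the pair is counted in the first term. Otherwise $|h^{(k)}(x)|\ge1/A$. Let $\theta\le\theta_0$ be the least dyadic number with
$$\delta\le\theta^k,\qquad|h^{(j)}(x)|\le\theta^{k-j}\quad(1\le j<k).$$
Choose $R$ with $|x-x_R|\le\theta$ and $|(f-P_R)^{(j)}(x_R)|\le\theta^{k-j}$ for $j<k$. Taylor's formula gives $|h^{(j)}(x_R)|\le8A\theta^{k-j}$ for $j<k$, so $f,g\sim R$. Also $|h^{(k)}(x_R)|\ge\frac3{4A}$. If we partition $[-A,A]$ into $O(1)$ intervals of length at most $\frac1{8A}$, then $f^{(k)}(x_R)$ and $g^{(k)}(x_R)$ lie in a separated pair.

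Put $t=(x-x_R)/\theta$, $h_R=f_R-g_R$ and $\delta'=\delta\theta^{-k}$. By minimality of $\theta$, either $\delta'>2^{-k}$ or $|h_R^{(j)}(t)|>2^{-k}$ for some $1\le j<k$. So $(f_R,g_R)$ is counted at $\Phi_R(x,y)$. The normalisations agree, and $\delta+|h'(x)|\ge\theta^k(\delta'+|h_R'(t)|)$.
\end{proof}

Finally, we sort the pairs in a $k$-family by distance. Splitting $\Omega$ into $O(1)$ pieces, we assume $\operatorname{diam}\Omega\le1$. For $\delta\le\rho\le1$, let $\mathcal B_\rho$ consist of the balls $B$ of radius $2\rho$ whose centres $w_B$ form a maximal $\rho$-separated subset of $\Omega$. They have bounded overlap.

The functions $(f_w-f_{w_B})/\rho$, for $w\in B\cap\Omega$, belong to $\cN_k(A')$. Parametrised by $(w-w_B)/\rho$, they form a $k$-family with constant $A'$. Let $\omega^B$ be $\rho^{-1}$ times the image of $\omega|_B$ in this family. If $\omega$ is $\delta$-Frostman, then $\omega^B$ is $(\delta/\rho)$-Frostman, and
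\begin{equation}\label{mass}
\|\omega^B\|\le2,\qquad\sum_{B\in\mathcal B_\rho}\rho\|\omega^B\|\lesssim\|\omega\|.
\end{equation}

\begin{lem}\label{whit}
For every $\lambda>0$,
$$|\{u_\delta[\omega]\ge\lambda\}|\le\sum_{\delta\le\rho\le1}\ \sum_{B\in\mathcal B_\rho}\rho\int\min\bigl\{1,\lambda^{-2}v_k^0[\omega^B,\omega^B;\delta/\rho]\bigr\}.$$
\end{lem}

\begin{proof}
Expand $u_\delta[\omega](x,y)^2$ as a sum over pairs $w,w'$. Let $\rho$ be the least dyadic number which is at least $\max\{\delta,|w-w'|\}$, and choose $B\in\mathcal B_\rho$ containing both points. Put $h=(f_w-f_{w'})/\rho$. If $\delta/\rho<\frac1{8A}$, then $|w-w'|>\rho/2$ and $|h(x)|<\frac1{4A}$. By \eqref{cin}, we then have $|h^{(j)}(x)|\ge\frac1{2A}$ for some $1\le j\le k$. So in all cases the pair is counted by $v_k^0[\omega^B,\omega^B;\delta/\rho]$ at $(x,(y-f_{w_B}(x))/\rho)$. Now use the subadditivity of $\min\{1,\cdot\}$ and integrate.
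\end{proof}

\section{Proof of Theorem \ref{A}}

We first bound the truncated pair function, allowing an error that can be absorbed later. For a given $q$, write
$$E(\omega,\delta)=\sum_{\delta\le\eta\le1}\int u_\eta[\omega]^q.$$

\begin{lem}\label{absorb}
Let $k\ge1$ and $1<q\le1+\frac1k$. There is $C=C(k,q)$ such that, for measures $\omega_1,\omega_2$ on $\cN_k(A)$ with sum $\omega$ and for $0<\sigma\le1$,
$$\int\min\{1,v_k^0[\omega_1,\omega_2;\delta]\}\lesssim N^{k-1}\Bigl(\sigma^{-C}\|\omega\|^{1+\frac1k}+\sigma E(\omega,\delta)\Bigr).$$
\end{lem}

\begin{proof}
We use induction on $k$, for all $A$ at once. The left side is $O(1)$, so assume $\|\omega\|\le1$. By \eqref{base}, we may also assume $k\ge2$ and $\delta\le\theta_0^k$. Apply Lemma \ref{dec}. Its first term is covered by the induction hypothesis.

Fix one of the $O(N)$ choices of $(J_1,J_2,\theta)$, and put
$$X_R=\int\min\{1,v_{k-1}^0[\omega_{1,R},\omega_{2,R};\delta\theta^{-k}]\},\qquad E_R=E(\omega_{1,R}+\omega_{2,R},\delta\theta^{-k}).$$
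We must estimate $\sum_R\theta^{k+1}X_R$. Write $a_i=\|\omega_{i,R}\|$ and $a=a_1+a_2$. By \eqref{sumu},
\begin{equation}\label{ER}
a^q\lesssim E_R,\qquad\sum_R\theta^{k+1}E_R\lesssim E(\omega,\delta).
\end{equation}
Let $C'=C(k-1,q)$, and define $s\in(0,1]$ by $\sigma^{-C'}s^{1+\frac1{k-1}-q}=\sigma$. Thus $s$ is a fixed power of $\sigma$.

\emph{Case 1: $a\le s$.} The induction hypothesis gives
$$X_R\lesssim N^{k-2}(\sigma a^q+\sigma E_R)\lesssim N^{k-2}\sigma E_R.$$

\emph{Case 2: $a>s$ and $\min\{a_1,a_2\}\le\sigma^2s^2$.} Say $a_2$ is the smaller one, and let $u_i=u_{\delta\theta^{-k}}[\omega_{i,R}]$. The pair function is at most $u_1u_2$. Distinguishing $u_1\ge1/\sigma$ from $u_1<1/\sigma$, we see that $\min\{1,u_1u_2\}\le\sigma u_1^q+u_2/\sigma$. Since $s^2\le a^q$,
$$X_R\lesssim\sigma E_R+\sigma s^2\lesssim\sigma E_R.$$

\emph{Case 3: $\min\{a_1,a_2\}>\sigma^2s^2$.} If there are $m$ such cells, Lemma \ref{tang} gives $m\theta^k\sigma^2s^2\lesssim m^{1/(k+1)}\|\omega\|$. Since $X_R\lesssim1$, these cells contribute at most a constant times
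$$\theta^{k+1}m\lesssim(\sigma^{-2}s^{-2}\|\omega\|)^{1+\frac1k}.$$

Summing the first two cases by \eqref{ER} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix the family and $\delta$. Let $H$ be the least constant such that $\int u_\eta[\omega]^q\le H\|\omega\|$ for all $\eta\in[\delta,1]$ and all $\eta$-Frostman $\omega$. It is finite, because $u_\eta\le1/\delta$ and $\int u_\eta\lesssim\|\omega\|$.

Take such $\eta$ and $\omega$. For $\eta\le\rho\le1$ and $B\in\mathcal B_\rho$, a change of variables gives
$$\rho E(\omega^B,\eta/\rho)=\sum_{\eta\le\eta'\le\rho}\int u_{\eta'}[\omega|_B]^q\le NH\omega(B).$$
Apply Lemma \ref{whit} at scale $\eta$, and then Lemma \ref{absorb} with $\omega_1=\omega_2=\omega^B/\lambda$. By \eqref{mass},
$$|\{u_\eta[\omega]\ge\lambda\}|\lesssim N^{k+1}\lambda^{-q}(\sigma^{-C}+\sigma H)\|\omega\|.$$
The region $u_\eta\le1$ contributes $O(\|\omega\|)$ to $\int u_\eta^q$. Summing over dyadic $\lambda\in[1,1/\delta]$, we obtain
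$$H\lesssim N^{k+2}(\sigma^{-C}+\sigma H).$$
Choose $\sigma$ to be a small multiple of $N^{-k-2}$ and absorb the last term.
\end{proof}

\section{Proof of Theorem \ref{B}}

We need the following consequence of Christ's theorem \cite{Ch} on convolution with the moment curve. Let $k\ge2$ and $\gamma(x)=\bigl((-x)^k/k!,\dots,x^2/2,-x\bigr)$. There is $r=r(k)\in(1,2)$ such that
\begin{equation}\label{christ}
\int_{-2}^2\int_{\R^k}\psi_1(z)\psi_2(z+\kappa\gamma(x))\,dz\,dx\lesssim\|\psi_1\|_r\|\psi_2\|_r
\end{equation}
for $\psi_1,\psi_2\ge0$ and $|\kappa|$ comparable to $1$. Put $b_k=1+\frac{2-r}{24(k+1)}$.

The first step is a power gain for curves whose $k$-th derivatives are almost constant.

\begin{lem}\label{one}
Let $k\ge2$ and $1<b\le b_k$, and let $K\ge\max\{256,4A\}$ be a power of $4$. Let $\omega_1,\omega_2$ be measures on $\cN_k(A)$. Suppose that $|f^{(k)}-\kappa_i|\le1/K$ on $[-2,2]$ for $f\in\operatorname{spt}\omega_i$, where $|\kappa_1-\kappa_2|\ge1/A$. Write $\mu_i(R)=\omega_i\{f\sim R\}$. Then, for any $K^{-1}$-grid,
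$$\sum_R(\mu_1(R)\mu_2(R))^{b/2}\lesssim K^{1-(k+\frac1{12})(b-1)}(\|\omega_1\|\|\omega_2\|)^{b/2},$$
with a constant independent of $K$.
\end{lem}

\begin{proof}
Normalise $\|\omega_i\|=1$ and put $\mu=K^{-k-1/12}$. Call $R$ \emph{rich} if $\min_i\mu_i(R)\ge\mu$. For any other cell, $(\mu_1\mu_2)^{b/2}\le\mu^{b-1}(\mu_1+\mu_2)$. These cells contribute $O(K\mu^{b-1})$, as required. Since $\mu_i\le1$ and $b\le b_k$, it remains to prove
\begin{equation}\label{rich}
\sum_{R\text{ rich}}(\mu_1(R)\mu_2(R))^{1/2}\lesssim K^{1-(2-r)/24}.
\end{equation}

\emph{Step 1.} Tile $\R^{k+1}$ by cubes of side $1/K$. Suppose that $m$ of them contain a rich cell, and let $X$ be their union. We show that $X$ is small. Select one rich cell in each of these cubes, and let $m_T$ count the selected cells with parent $T$ at scale $K^{-1/2}$.

The children of $T$ have $O(K^{1/2})$ abscissae. Over each abscissa, their last coordinate varies by $O(K^{-1/2})$ and the others vary by $O(K^{-1})$. Hence $m_T\lesssim K$. Rescale by $T$ and apply Lemma \ref{tang} with $J_i=[\kappa_i-\frac1K,\kappa_i+\frac1K]$. Since $k\ge2$,
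$$m_T\,\mu\lesssim K^{1/3}(\mu_1(T)+\mu_2(T)).$$
As $\sum_T\mu_i(T)\lesssim K^{1/2}$, we get $m\lesssim K^{5/6}/\mu$. That is, $|X|\lesssim K^{-1/12}$.

\emph{Step 2.} For $(x,y)\in\R\times\R^k$, let $\pi_i(x,y)=\jet P(0)$, where $P$ is the polynomial with $P^{(k)}\equiv\kappa_i$ and $\jet P(x)=y$. The map $y\mapsto\pi_1(x,y)$ preserves volume, and $\pi_2-\pi_1=(\kappa_2-\kappa_1)\gamma(x)$. For a large constant $C_1$, set
$$\phi_i(z)=\omega_i\{f:|\jet f(0)-z|\le C_1/K\},\qquad\text{so that }\int\phi_i\lesssim K^{-k}.$$
Let $U$ be one of the cubes of $X$ and let $(x,y)\in U$. Each $f\in\operatorname{spt}\omega_i$ satisfies $f\sim R$ for $O(1)$ cells $R\in U$. If there is such a cell, then $|\jet f(0)-\pi_i(x,y)|\lesssim1/K$. Thus $\sum_{R\in U}\mu_i(R)\lesssim\phi_i(\pi_i(x,y))$.

By Cauchy--Schwarz in each cube, the left side of \eqref{rich} is at most a constant times
$$K^{k+1}\int_X(\phi_1\circ\pi_1)^{1/2}(\phi_2\circ\pi_2)^{1/2}\lesssim K^{k+1}|X|^{1-r/2}K^{-k}.$$
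Here we used H\"older's inequality and \eqref{christ} with $\psi_i=\phi_i^{1/r}$. Step 1 now gives \eqref{rich}.
\end{proof}

\begin{lem}\label{gain}
Let $k\ge2$ and $1<b\le b_k$. For any measures $\omega_1,\omega_2$ on $\cN_k(A)$, any separated $J_1,J_2$ and any $\theta$-grid,
$$\sum_R\theta^{k+1}(\|\omega_{1,R}\|\|\omega_{2,R}\|)^{b/2}\lesssim\theta^{(b-1)/13}(\|\omega_1\|\|\omega_2\|)^{b/2}.$$
\end{lem}

\begin{proof}
With $s=1-(k+\frac1{13})(b-1)$, the claim reads
$$\sum_R(\mu_1(R)\mu_2(R))^{b/2}\lesssim\theta^{-s}(\|\omega_1\|\|\omega_2\|)^{b/2}.$$
Fix $K$ so large that Lemma \ref{one}, for the class $\cN_k(A')$, holds with the factor $K^s$ and implicit constant $1$. From now on constants may depend on $K$. We may assume $\theta\le1/(10AK)$. Let $\theta_*$ be the largest number of the form $K^l\theta$ not exceeding $1/(10AK)$, and assign parents along the scales $\theta,K\theta,\dots,\theta_*$.

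Only $O(1)$ cells $T_*$ at scale $\theta_*$ are met by functions in $\cN_k(A)$, so it suffices to treat the descendants of one of them. Split $\omega_i$ into $O(1)$ pieces $\omega_i'$ according to which interval of length $1/K$ contains $f^{(k)}(x_{T_*})$. If $\kappa_i$ is the midpoint of that interval, then on the piece
$$|f^{(k)}(x)-\kappa_i|\le1/K\qquad\text{for }|x-x_{T_*}|\le4\theta_*.$$
This range contains the interval used in rescaling by $T_*$ or by any of its descendants. Since $J_1,J_2$ are separated, only pairs of pieces with $|\kappa_1-\kappa_2|\ge\frac1{2A}-\frac2K\ge\frac1{4A}$ contribute.

Fix such a pair. Let $\Sigma_l$ be the sum of $(\omega_1'\{f\sim T\}\,\omega_2'\{f\sim T\})^{b/2}$ over the descendants $T$ at scale $K^l\theta$. Rescaling by each $T$ and applying Lemma \ref{one} gives $\Sigma_{l-1}\le K^s\Sigma_l$. Iterating proves the claim.
\end{proof}

This gain allows us to insert a negative power of the angle.

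\begin{lem}\label{angle}
Let $k\ge2$, $b=\min\{b_2,\dots,b_k\}$ and $\beta=\frac{b-1}{26k}$. For measures $\omega_1,\omega_2$ on $\cN_k(A)$, uniformly in $\delta$,
$$\int v_k^\beta[\omega_1,\omega_2;\delta]^{b/2}\lesssim(\|\omega_1\|\|\omega_2\|)^{b/2}.$$
\end{lem}

\begin{proof}
Keeping $b$ and $\beta$ fixed, we prove the bound for $v_j^\beta$ by induction on $j\le k$. If $j=1$ or $\delta\gtrsim1$, use \eqref{base} and H\"older's inequality. Otherwise use Lemma \ref{dec}, the subadditivity of $t^{b/2}$, the induction hypothesis and Lemma \ref{gain}. The resulting constant is at most a multiple of
$$1+\sum_\theta\theta^{-k\beta+(b-1)/13}\lesssim1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $B\in\mathcal B_\rho$, and write $\nu=\omega^B$, $\delta'=\delta/\rho$ and $v=v_k^0[\nu,\nu;\delta']$. We rename the constant of the rescaled family $A$. By Lemma \ref{whit} and \eqref{mass}, it is enough to prove
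\begin{equation}\label{goal}
\int\min\{1,v/\lambda^2\}\lesssim\lambda^{-q}(\log\lambda)^C\|\nu\|.
\end{equation}
Let $\alpha$ be the largest dyadic number not exceeding $\lambda^{-4/\beta}$. If $\delta'\ge\alpha^2$, then \eqref{goal} follows from Theorem \ref{A}, because $\min\{1,v/\lambda^2\}\le(u_{\delta'}[\nu]/\lambda)^q$. So assume $\delta'<\alpha^2$.

\emph{Step 1: small angles.} Let $v_{\rm small}$ be the part of $v$ coming from pairs with $|h'(x)|\le\alpha$. Then $v_{\rm small}\le(2\alpha)^\beta v_k^\beta[\nu,\nu;\delta']$. Lemma \ref{angle} and $\|\nu\|\le2$ give
$$\int\min\{1,v_{\rm small}/\lambda^2\}\le\int v_{\rm small}^{b/2}\lesssim\alpha^{\beta/2}\|\nu\|^b\lesssim\lambda^{-2}\|\nu\|.$$

\emph{Step 2: large angles.} Every remaining pair satisfies $\theta\le|h'(x)|\le4A\theta$ for one of the $O(\log\lambda)$ dyadic numbers $\theta\in[\alpha,\frac12]$. Fix $\theta$ and use the $\theta$-grid of order $2$. Choose $R$ with $|x-x_R|\le\theta$ and $|(f-P_R)^{(j)}(x_R)|\le\theta^{2-j}$ for $j=0,1$. Since $|h(x)|\le2\theta^2$, Taylor's formula gives $f,g\sim R$.

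The part of $v$ assigned to $R$ is supported in a set of area $O(\theta^3)$. By \eqref{trans}, its integral is at most a constant times $\nu\{f\sim R\}^2/\theta=\theta^3\|\nu_R\|^2$. So this value of $\theta$ contributes at most a constant times
$$\sum_R\theta^3\min\{1,\|\nu_R\|^2/\lambda^2\}\le\lambda^{-q}\sum_R\theta^3\|\nu_R\|^q\lesssim\lambda^{-q}\int u_{\theta^2}[\nu]^q,$$
where we used \eqref{sumu} for order $2$. The measure $\nu$ is $\theta^2$-Frostman and $\log\frac1\theta\lesssim\log\lambda$. Theorem \ref{A} therefore bounds the last integral by a multiple of $(\log\lambda)^C\|\nu\|$. Summing over $\theta$ proves \eqref{goal}.
\end{proof}

\section{Proof of Lemma \ref{tang}}

Let $m=\#\cR\ge1$. We have to show that
$$\sum_{R\in\cR}\min\{\mu_1(R),\mu_2(R)\}\lesssim m^{\frac1{k+1}}(\|\omega_1\|+\|\omega_2\|).$$
If $\theta\gtrsim1$, each function meets $O(1)$ cells and this is trivial. So assume that $\theta$ is small in terms of $k$ and $A$. We begin with the rigidity of separated tuples.

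\begin{lem}\label{rigid}
There are separated intervals $I_1,\dots,I_{k+1}\subset[-1,1]$, with lengths and mutual distances $\gtrsim1$, having the following property. Let $f,g\sim R$ with $|(f-g)^{(k)}(x_R)|\ge\frac1{2A}$, and put $\Gamma=\jet f_R-\jet g_R$. Then
$$\Xi(t_1,\dots,t_k)=\sum_{i=1}^k(-1)^{i-1}\Gamma(t_i)$$
is injective on $I_1\times\dots\times I_k$, and $|\det D\Xi|\gtrsim1$ there.
\end{lem}

\begin{proof}
Let $h=f_R-g_R$ and $\kappa=h^{(k)}(0)$, so that $|\kappa|\ge\frac1{2A}$. Since $|h^{(k+1)}|\le2A\theta$, the entries of $\Gamma'=(h',\dots,h^{(k)})$ are within $O(\theta)$ of bounded polynomials of degrees $k-1,\dots,0$. Their leading coefficients are $\kappa/(k-1)!,\dots,\kappa$. By Vandermonde's formula,
$$|\det D\Xi|=c_k|\kappa|^k\prod_{i<j\le k}|t_i-t_j|+O(\theta),\qquad c_k>0.$$
This is $\gtrsim1$ at $t_i=i/(k+2)$. Moreover $\|\Xi\|_{C^2}\lesssim1$. By the quantitative inverse function theorem, we may take for $I_i$ an interval of small fixed length around $i/(k+2)$.
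\end{proof}

For $f\in\cN_k(A)$ and $z\in\R^k$, define the \emph{leaf}
$$\ell(f,z)=\bigl\{\bigl(x,(f^{(j)}(x)+\theta^{k-j}z_j)_{0\le j<k}\bigr):|x|\le2\bigr\}\subset\R^{k+1}.$$
It does not depend on any cell. Near a cell $R$ we use the coordinates
$$\Theta_R(t,\zeta)=\bigl(x_R+\theta t,(P_R^{(j)}(x_R+\theta t)+\theta^{k-j}\zeta_j)_{0\le j<k}\bigr),$$
which have constant Jacobian. In these coordinates the leaf is $\zeta=\jet f_R(t)+z$.

\begin{lem}\label{bez}
Let $G$ be a nonzero polynomial on $\R^{k+1}$ of degree at most $D$, where $D\ge1$. For almost every $z$, the leaf $\ell(f,z)$ contains $O(D)$ zeros of $G$.
\end{lem}

\begin{proof}
By analyticity, $Y(x,f(x))=0$ for an irreducible polynomial $Y$ of degree at most $A$. Differentiating gives $(\partial_yY)^{2j-1}f^{(j)}=Y_j(x,f)$ along the graph, for $j\ge1$ and polynomials $Y_j$ of bounded degree. Multiply the restriction of $G$ to the leaf by $(\partial_yY)^{2kD}$. The result is a polynomial in $(x,f(x))$ of degree $O(D)$.

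The polynomial $\partial_yY$ has finitely many zeros on the graph. So, by B\'ezout's theorem, $G$ either has $O(D)$ zeros on the leaf or vanishes on all of it. The zero set of $G$ is null, so by Fubini's theorem the second case occurs only for a null set of $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tang}]
\emph{Step 1: the partition.} Choose $M\lesssim1$ so that $|\jet f_R|\le(M-1)/(2k)$ on $[-1,1]$ whenever $f\sim R$. Put $U=[-1,1]\times[-2M,2M]^k$, and let $l$ be an integer depending on $k$ and $A$, to be chosen.

The polynomial ham sandwich theorem \cite{ST} says that any $n$ bounded open sets in $\R^{k+1}$ can be bisected simultaneously by a polynomial of degree $O(n^{1/(k+1)})$. Apply it to the sets $\Theta_R(U)$, $R\in\cR$, then to their halves, and so on, $l$ times. The product $G$ of these polynomials has degree $D\lesssim_lm^{1/(k+1)}$. For each $R\in\cR$, every connected component of $U\cap\{G\circ\Theta_R\ne0\}$ has volume at most $2^{-l}|U|$.

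For $f\sim R$, let $Z(f,R)$ be the set of $z\in[-M,M]^k$ such that $G$ vanishes at a point of $\ell(f,z)$ with $|x-x_R|\le\theta$. We say that $f$ is \emph{cut at $R$} if $|Z(f,R)|\ge\frac1{2k+2}$. A zero on a leaf is counted for $O(1)$ cells $R$ with $f\sim R$. Integrating Lemma \ref{bez} in $z$, we obtain
\begin{equation}\label{cut}
\#\{R\in\cR:f\sim R,\ f\text{ is cut at }R\}\lesssim D.
\end{equation}

\emph{Step 2: counting tuples.} Let $f,g\sim R\in\cR$, with $f^{(k)}(x_R)\in J_1$ and $g^{(k)}(x_R)\in J_2$. We claim that one of them is cut at $R$. Suppose not.

For $z\in[0,1]^k$ and $(t_1,\dots,t_k)\in I_1\times\dots\times I_k$, put
$$z^0=z,\qquad z^i=z^{i-1}+(-1)^{i-1}\Gamma(t_i)\quad(1\le i\le k).$$
All these vectors lie in $[-M,M]^k$. Consider the chain of $k+1$ leaves
$$\ell(f,z^0),\ \ell(g,z^1),\ \ell(f,z^2),\ \dots,$$
restricted to $|x-x_R|\le\theta$. The leaves numbered $i-1$ and $i$ meet at $t=t_i$. So the chain is a connected subset of $\Theta_R(U)$.

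For a fixed tuple, each $z^i$ is a translate of $z$. Since neither function is cut, the set of $z$ for which the chain meets $\{G=0\}$ has measure less than $\frac12$. By Fubini's theorem we can fix $z$ so that the chain avoids $\{G=0\}$ for at least half of the tuples, in measure. These chains share their first leaf, so they lie in a single component.

Let $\varphi\in\{f_R,g_R\}$ correspond to the last leaf, and stop on that leaf at a time $t_{k+1}\in I_{k+1}$. In the coordinates $\Theta_R$, the endpoint is
$$\bigl(t_{k+1},\ \jet\varphi(t_{k+1})+z+\Xi(t_1,\dots,t_k)\bigr).$$
By Lemma \ref{rigid}, the endpoint determines $(t_1,\dots,t_{k+1})$, and this map has Jacobian $\gtrsim1$ in absolute value. Hence the component has volume at least some $c=c(k,A)>0$. Choosing $l$ with $2^{-l}|U|<c$ gives a contradiction.

\emph{Step 3: conclusion.} By Step 2, for each $R\in\cR$ there is $i\in\{1,2\}$ such that every function counted by $\mu_i(R)$ is cut at $R$. Therefore, by \eqref{cut},
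\begin{align*}
\sum_{R\in\cR}\min\{\mu_1(R),\mu_2(R)\}
&\le\sum_{R\in\cR}(\omega_1+\omega_2)\{f:f\sim R,\ f\text{ is cut at }R\}\\
&\lesssim m^{\frac1{k+1}}(\|\omega_1\|+\|\omega_2\|).\qedhere
\end{align*}
\end{proof}

\end{document}
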